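\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{{\bf Theorem}}[section]
\newtheorem{lem}[thm]{{\bf Lemma}}
\newtheorem{cor}[thm]{{\bf Corollary}}
\newtheorem{prop}[thm]{{\bf Proposition}}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Minimal dilatations on punctured surfaces]{The sharp asymptotic behavior of minimal pseudo-Anosov dilatations on punctured surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Denote by $\delta_{g,n}$ the smallest dilatation of a pseudo-Anosov mapping class in genus $g$ with $n$ punctures. Kin and Takasawa showed that $\limsup_n n\log\delta_{g,n}/\log n\le 2$ under an arithmetic condition on $g$, and asked whether the limit exists. We prove that for every $g\ge2$,
$$\lim_{n\to\infty}\frac{n\log\delta_{g,n}}{\log n}=1,$$
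and in fact $n\log\delta_{g,n}=\log n-\log\log n+O_g(1)$. We also prove that $\log\delta_{g,n}$ is comparable to $\log(2+n/g)/(g+n)$, uniformly in $g\ge2$ and $n\ge0$. The lower bound is obtained by counting saddle connections at a point of short period. The examples which match it are built from square-tiled surfaces.
\end{abstract}
\maketitle

\section{Introduction}

Write $\varSigma_{g,n}$ for the orientable surface of genus $g$ with $n$ punctures. We regard punctures as marked points on a closed surface, and mapping classes are allowed to permute them. A mapping class which is neither periodic nor reducible is {\it pseudo-Anosov} \cite{FLP,FM}. It has a representative which stretches one measured foliation by a factor $\lambda>1$, the {\it dilatation}, and shrinks a transverse one by the same factor. The dilatations on $\varSigma_{g,n}$ attain a minimum $\delta_{g,n}$.

Penner \cite{Penner} proved that
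\begin{equation}\label{eq_Penner}
\log\delta_{g,n}\ge\frac{\log2}{12g-12+4n},
\end{equation}
and that $\log\delta_{g,0}$ has order $1/g$. In genus $0$ and $1$ the order of $\log\delta_{g,n}$ is $1/n$ \cite{HK,Tsai}, and in genus $0$ the limit of $n\log\delta_{0,n}$ was found by Tsang and Zeng \cite{TZ}. For fixed $g\ge2$, Tsai \cite{Tsai} discovered that the order is $\log n/n$. Her upper bound was sharpened by means of the magic $3$-manifold.

\begin{thm}[Kin--Takasawa \cite{KT}]\label{thm_KT}
Let $g\ge2$, and assume that for each $0\le s\le g$ one of $s$, $s+1$ is coprime to $2g+1$. Then
$\limsup_{n\to\infty} n\log\delta_{g,n}/\log n\le2$.
\end{thm}

\noindent
In the other direction, Yazdi \cite{Y1} proved for each $\alpha>0$ that
$$\log\delta_{g,n}\ge \frac{C_\alpha}{g^{2+\alpha}}\,\frac{\log|\chi|}{|\chi|},\qquad |\chi|=2g-2+n.$$
To our knowledge these are the best bounds so far for fixed $g$ and large $n$. Kin and Takasawa asked whether the condition on $g$ in Theorem~\ref{thm_KT} can be removed, and they posed the following.

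\begin{ques}[\cite{KT}]\label{ques_KT}
For fixed $g\ge2$, does $n\log\delta_{g,n}/\log n$ converge as $n\to\infty$, and if so, to what?
\end{ques}

\noindent
Our main theorem answers both questions.

\begin{thm}\label{thm_main}
For every $g\ge2$ we have $n\log\delta_{g,n}=\log n-\log\log n+O_g(1)$ as $n\to\infty$. In particular
$$\lim_{n\to\infty}\frac{n\log\delta_{g,n}}{\log n}=1.$$
\end{thm}

It follows from two explicit inequalities.

\begin{thm}\label{thm_upper}
Let $g\ge2$ and $n\ge1$. If $d$ is a positive divisor of $g-1$ coprime to $n$, for example $d=1$, then
$$(\delta_{g,n}^{\,n}-1)(\delta_{g,n}^{\,d}-1)\le2.$$
\end{thm}

\begin{thm}\label{thm_lower}
For all $g\ge2$ and $n\ge0$,
$$\delta_{g,n}^{\,n+4g-3}\,(\delta_{g,n}^{\,12g-12}-1)\ge\tfrac14.$$
\end{thm}

Let $W\colon[0,\infty)\to[0,\infty)$ be the inverse function of $y\mapsto ye^y$. It satisfies $W(x)=\log x-\log\log x+o(1)$ as $x\to\infty$.

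\begin{cor}\label{cor_W}
For $g,n,d$ as in Theorem~\ref{thm_upper},
$$W(n/g)-20\le n\log\delta_{g,n}\le W(n/d)+\log4.$$
Thus, if $\gcd(n,g-1)=1$, then $n\log\delta_{g,n}$ differs from $W(n/g)$ by at most an absolute constant.
\end{cor}

We now let $g$ vary as well. Following Tsai, Yazdi \cite{Y1,Y2} asked for the behavior of $\log\delta_{g,n}$ as a function of two variables. Its order was known to be $1/g$ along rays $g=rn$ with $r$ rational, with constants depending on $r$ (Valdivia \cite{Valdivia}), and uniformly in a region $g\ge Cn\log^2n$ (Yazdi \cite{Y2}). We determine the order everywhere.

\begin{thm}\label{thm_plane}
There is an absolute constant $C$ such that for all $g\ge2$ and $n\ge0$,
$$\frac1C\cdot\frac{\log(2+n/g)}{g+n}\le\log\delta_{g,n}\le C\cdot\frac{\log(2+n/g)}{g+n}.$$
\end{thm}

\begin{rem}
It is conjectured in \cite{Y1} that $\log\delta_{g,n}\ge \frac cg\frac{\log|\chi|}{|\chi|}$ for an absolute constant $c>0$. Since $\log(g+n)\le\log g+\log(2+n/g)$, Theorem~\ref{thm_plane} proves this, even with $c/\log g$ in place of $c/g$.
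\end{rem}

Our lower bound starts from Tsai's idea of forgetting the punctures in order to find a point of negative index and bounded period. We use Nielsen classes instead of Lefschetz numbers, which makes the period linear in $g$. We then replace the estimate for Markov partitions by a count in the flat metric. The count uses rectangles spanned by saddle connections, which are familiar from Gu\'eritaud's description of veering triangulations \cite{Gueritaud}.

For the upper bound we take a root of a multitwist on a square-tiled surface and compose it with a map which advances the punctures by one step along a closed path. When $d=1$ the first map is a root of degree $2g-1$ of a Dehn twist; such roots were found by Margalit and Schleimer \cite{MS}. Lengthening a cycle of punctures without raising the dilatation is a device already used in \cite{Tsai}. In the range $n\ll g$ of Theorem~\ref{thm_plane} we use a fibered cone, and we adjust the genus by adding a class of norm $2$, following \cite{ALM,Y2}.

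We do not determine the bounded term in Theorem~\ref{thm_main}.

\begin{ques}
Fix $g\ge 2$. Does $\delta_{g,n}^{\,n}\log\delta_{g,n}$ converge as $n\to\infty$ within a residue class modulo $g-1$? Does the limit depend on the class?
\end{ques}

\section{Roots of polynomials}

The next lemma converts our polynomial inequalities into estimates for the entropy.

\begin{lem}\label{lem_roots}
Let $t>1$ be real and let $n,d,g$ be positive integers.
\begin{enumerate}
\item If $(t^n-1)(t^d-1)\le2$, then $n\log t\le W(n/d)+\log4$.
\item If $(t^n-1)(t^d-1)\le4$, then $n\log t\le\log(5+5n/d)$.
\item If $t^{n+4g-3}(t^{12g-12}-1)\ge\frac14$, then $n\log t\ge W(n/g)-20$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $y=n\log t$. We use $t^d-1\ge dy/n$, $W(x)\le x$, and $W(cx)\le W(x)+\log c$ for $c\ge1$.

(1) We may assume $y>1$. Then $ye^y\le2y(e^y-1)\le4n/d$, so $y\le W(4n/d)$.

(2) We have $y(e^y-1)\le4n/d$. This fails if $y>\log(5+5n/d)$.

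(3) If $g\log t\ge1$, then $y\ge n/g\ge W(n/g)$. Otherwise $t^{4g-3}<e^4$ and $t^{12g-12}-1\le12e^{12}gy/n$. Hence $n/g\le48e^{16}ye^y\le e^{20}ye^y$, and $W(n/g)\le y+20$.
\end{proof}

\section{Flat structures and periodic points}

In this section $S$ is a closed oriented surface of genus $g\ge2$ with a set $P$ of $n$ marked points, and $\Phi$ is a pseudo-Anosov homeomorphism of $(S,P)$ with dilatation $\lambda$.

The invariant foliations define a singular flat metric in which $\Phi$ multiplies horizontal lengths by $\lambda$ and vertical lengths by $\lambda^{-1}$. A point $z$ has $k(z)$ horizontal prongs and $k(z)$ vertical prongs. We have $k(z)=2$ at regular points, and $k(z)=1$ only if $z\in P$. The Euler--Poincar\'e formula $\sum_z(k(z)-2)=4g-4$ gives
\begin{equation}\label{eq_EP}
\sum_{k(z)\ge3}(k(z)-2)\le n+4g-4.
\end{equation}

\subsection{A point of short period}

\begin{lem}\label{lem_period}
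Either $\lambda^{12g-12}\ge2$, or there are $1\le\ell\le12g-12$ and $x\in S$ such that $\Phi^\ell$ fixes $x$ and every prong at $x$.
\end{lem}

\begin{proof}
Forget $P$, and cut $S$ along the canonical reduction system of the resulting mapping class. Let $Y$ be a component and $r$ its period. Then $\chi(Y)<0$ and $r|\chi(Y)|\le2g-2$. The first return class on $Y$ is pseudo-Anosov or periodic.

Suppose that it is pseudo-Anosov, with dilatation $\lambda'$. Flat lengths of curves grow by a factor of at most $\lambda$ under $\Phi$, so $\lambda'\le\lambda^r$. By \eqref{eq_Penner}, $\log\lambda'\ge\log2/(6|\chi(Y)|)$. Hence $\lambda^{12g-12}\ge2$.

Suppose that it is periodic, of order $o$. If $Y=S$, then $o\le4g+2\le12g-12$ by Wiman's bound (see \cite{FM}). Otherwise $o\le6|\chi(Y)|$, because a noncompact orientable hyperbolic $2$-orbifold has Euler characteristic at most $-1/6$. In both cases $\ell=ro\le12g-12$.

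The map $\Phi^\ell$ is homotopic on $S$ to a homeomorphism which is the identity on a subsurface isotopic to $Y$. The fixed subgroup of the Nielsen class of this subsurface contains $\pi_1(Y)$, so it has rank at least $2$. By \cite[Theorem~1.1]{JWZ}, a fixed point class of a self-map of a closed hyperbolic surface has index at most $1$ minus the rank of its fixed subgroup, except that the bound is $\chi(S)$ when this subgroup is all of $\pi_1(S)$. Our class therefore has negative index. By homotopy invariance, $\Phi^\ell$ has a fixed point $x$ of negative index. The index of $x$ is $1-k(x)$ if the prongs at $x$ are fixed, and is $1$ otherwise. So they are fixed.
\end{proof}

The rest of the section proves the following.

\begin{prop}\label{prop_key}
If $\Phi^\ell$ fixes a point $x$ and every prong at $x$, then $\lambda^{n+4g-3}(\lambda^\ell-1)\ge\frac14$.
\end{prop}

\subsection{Crossings and nodes}

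Put $\mu=\lambda^\ell$. We may assume $\mu<2$. Let $O$ be the orbit of $x$; then $\Phi^\ell$ fixes every prong at every point of $O$. Let $Z$ be the union of $O$ and the set of points with $k(z)\ne2$.

A {\it saddle connection} is an oriented straight segment with endpoints in $Z$ and interior disjoint from $Z$. No saddle connection is horizontal or vertical, since a power of $\Phi$ would fix it and change its length. So each prong at a point of $O$ extends to an infinite half-leaf, which is dense in $S$. We call it a {\it ray} and parametrize it by arc length.

A {\it crossing} is an equality $H(\alpha)=V(\beta)$, where $H$ is a horizontal ray, $V$ is a vertical ray and $\alpha,\beta>0$. Its {\it size} is $\alpha\beta$. Crossings exist by density, and $\Phi$ preserves sizes. Applying a power of $\Phi$ we can arrange $1\le\beta<\lambda$, and only finitely many such crossings have size below a given bound. Hence there is a smallest size $A>0$.

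The prongs at $z\in Z$ cut a neighborhood of $z$ into $2k(z)$ {\it quadrants}. A quadrant is positive if its horizontal side precedes its vertical side in the counterclockwise order, and negative otherwise. Signs alternate around $z$ and are preserved by $\Phi$.

A {\it node} of a quadrant $Q$ is a pair $(a,b)\in(0,\infty)^2$ giving the horizontal and vertical lengths of a saddle connection which starts in $Q$. A bounded set contains finitely many nodes. Let $U\subset[0,\infty)^2$ be a closed rectangle or triangle with two sides on the axes. If $U$ contains no node of $Q$, then following straight segments from $z$ defines a map $U\to S$. Away from the origin this map avoids $Z$, is a local isometry, and respects the horizontal and vertical directions. We say that $U$ {\it develops} in $Q$. If the only node in $U$ lies on $\partial U$, the same holds away from the origin and that node.

Fix a crossing $H(\alpha)=V(\beta)$ of size $A$. Let $Q_+$ and $Q_-$ be the positive and the negative quadrant along the initial prong of $H$.

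\begin{lem}\label{lem_node}
Each of $Q_+$ and $Q_-$ has a node $(a,b)$ with $ab\le(\mu-1)A$.
\end{lem}

\begin{proof}
Applying $\Phi^{-\ell}$ gives $H(\alpha/\mu)=V(\mu\beta)$. As $\Phi$ preserves the orientation of $S$, the ray $V$ crosses $H$ in the same direction at $H(\alpha)$ and at $H(\alpha/\mu)$. Put $\eta=(\mu-1)\beta$. The vertical segment $J=V([\beta,\mu\beta])$ has length $\eta$. It leaves $H(\alpha)$ on one side of $H$ and arrives at $H(\alpha/\mu)$ from the other side. Let $Q$ be the one of $Q_\pm$ on the first side, and $Q'$ the other.

Suppose that $[0,\alpha]\times[0,\eta]$ contains no node of $Q$, and develop it. Its bottom side is $H([0,\alpha])$ and its right side is $J$. Its top side starts at $H(\alpha/\mu)$ and runs backwards along $H$. Since this side has length $\alpha>\alpha/\mu$, it meets $H(0)\in Z$, a contradiction.

Suppose that $[0,\alpha/\mu]\times[0,\eta]$ contains no node of $Q'$, and develop it. Its right side is $J$ reversed. Its top side runs backwards along $H$ from $H(\alpha)$ to $H(\alpha-\alpha/\mu)$. The latter point is also the end of the left side, so it lies at parameter $\eta$ on a vertical ray. This crossing has size $(\mu-1)^2A/\mu<A$, a contradiction.

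So both rectangles contain a node, and both have area at most $(\mu-1)A$.
\end{proof}

\subsection{Counting saddle connections}

The set of nodes of $Q_\pm$ is invariant under $(a,b)\mapsto(\mu a,b/\mu)$. Hence it contains a node $(a_\pm,b_\pm)$ of least product. Let $s_\pm$ be the corresponding saddle connection. For $j\in\mathbb Z$, the saddle connection $\Phi^j(s_\pm)$ starts in $O$ and has lengths $(\lambda^ja_\pm,\lambda^{-j}b_\pm)$. These saddle connections are pairwise distinct, since they differ in their lengths or in the sign of their initial quadrant.

Call $\Phi^j(s_\pm)$ {\it short} if both of its lengths are less than $\sqrt A/2$. For each sign, this says that $j$ lies in an open interval of length
$$\frac{\log\bigl(A/(4a_\pm b_\pm)\bigr)}{\log\lambda}\ \ge\ T:=-\frac{\log\bigl(4(\mu-1)\bigr)}{\log\lambda},$$
by Lemma~\ref{lem_node}. Therefore
\begin{equation}\label{eq_short}
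\text{there are at least $2(T-1)$ short saddle connections.}
\end{equation}

Let a short saddle connection have lengths $(a,b)$. It has the least product in its initial quadrant. The triangle with vertices $(0,0)$, $(2a,0)$, $(0,2b)$ lies in the region $uv\le ab$, with equality only at $(a,b)$. So this triangle develops, and only $(0,0)$ and $(a,b)$ are sent to $Z$. We call it the {\it triangle} of the saddle connection, and we call $[0,a]\times[0,b]$ its {\it rectangle}. The sides of the rectangle at the initial point lie on rays.

\begin{lem}\label{lem_count}
At most $k(z)-1$ short saddle connections end at a given point $z\in Z$, and none ends in $O$.
\end{lem}

\begin{proof}
We show that every other configuration gives a crossing of size less than $A$.

If a short saddle connection ends in $O$, then two adjacent sides of its rectangle give a crossing of size $ab<A/4$.

Now consider two short saddle connections ending at $z$, with lengths $(a,b)$ and $(a',b')$. We place $z$ at the origin of the plane and develop their rectangles from there.
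\medskip

{\it They cannot end in the same quadrant.} Otherwise their initial points appear at $(a,b)$ and $(a',b')$. Neither point lies in the rectangle of the other, so we may assume $a<a'$ and $b>b'$. The vertical ray from the first point meets the horizontal ray from the second at $(a,b')$. The size of this crossing is $(a'-a)(b-b')<A/4$.
\medskip

{\it They cannot end in adjacent quadrants.} Suppose that the quadrants share a horizontal prong; the other case is symmetric. The initial points appear at $(a,b)$ and $(a',-b')$, say with $a\le a'$. The vertical ray from the first point runs along its own rectangle and then through the other one, to the point $(a,-b')$. If $a=a'$, it is a vertical saddle connection, which is impossible. If $a<a'$, we get a crossing of size $(a'-a)(b+b')<A/2$.
\medskip

Thus at most $k(z)$ short saddle connections end at $z$. Suppose that equality holds. Then they occupy all the quadrants of one sign. Go around $z$ in the direction in which each occupied quadrant is left through its horizontal side. The slopes of the saddle connections cannot increase strictly at every step of this cycle. So there are three consecutive quadrants $Q,R,Q'$ with the following properties: $R$ shares its horizontal side with $Q$ and its vertical side with $Q'$, and the lengths $(a,b)$ in $Q$ and $(a',b')$ in $Q'$ satisfy
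$$b/a\ge b'/a'.$$
If $k(z)=1$, then $Q=Q'$ and the slopes are equal.

Draw $Q,R,Q'$ as the south-west, north-west and north-east quadrants of the plane. The initial points appear at $(-a,-b)$ and $(a',b')$. The point $z$ is the midpoint of the hypotenuse of both triangles. The parts of the two triangles lying in $R$ have vertices
$$(0,0),\ (-a,0),\ (-a,b)\qquad\text{and}\qquad(0,0),\ (0,b'),\ (-a',b').$$
Since $b/a\ge b'/a'$, these parts cover $[-a,0]\times[0,b']$. Each of them is star-shaped about $z$ and meets $Z$ only at the origin. Hence this rectangle develops in $R$. Its left side continues the vertical ray from $(-a,-b)$, and its top side continues the horizontal ray from $(a',b')$. These rays meet at $(-a,b')$ in a crossing of size $(a+a')(b+b')<A$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_key}]
By Lemma~\ref{lem_count}, short saddle connections end only at points with $k(z)\ge3$. For such points $k(z)-1\le2(k(z)-2)$. Now \eqref{eq_short} and \eqref{eq_EP} give $2(T-1)\le2(n+4g-4)$. So $T\le n+4g-3$, which is the desired inequality.
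\end{proof}

\section{Thurston norm and fibered $3$-manifolds}

This section is needed only for Theorem~\ref{thm_plane}. Its purpose is the following.

\begin{prop}\label{prop_few}
There are constants $C_0,C_1$ such that $\log\delta_{g,n}\le C_1/g$ whenever $n\ge1$ and $g\ge C_0n$.
\end{prop}

We recall the results of Thurston \cite{Thurston} and Fried \cite{Fried}; see also \cite{McMullen}. Let $M$ be the compact mapping torus of a pseudo-Anosov class, and let $\xi_0\in H^1(M;\mathbb Z)$ be the class of the fibration. Then $\xi_0$ lies in an open cone $\mathcal C\subset H^1(M;\mathbb R)$ with these properties.
\begin{itemize}
\item The Thurston norm agrees on $\mathcal C$ with a linear function $e$.
\item Each primitive integral $\xi\in\mathcal C$ is the class of a fibration with connected fiber $F_\xi$ and pseudo-Anosov monodromy, and $e(\xi)=-\chi(F_\xi)$. The number of components of $\partial F_\xi$ on a boundary torus $T$ is the divisibility of $\xi|_T$.
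\item The logarithm of the dilatation extends to a continuous function $\mathrm{ent}$ on $\mathcal C$, homogeneous of degree $-1$.
\item All these monodromies are first return maps of one flow. If $\mathfrak d\in H_1(T)$ is the sum of the closed orbits on $T$ traced by the stable prongs, then the components of $\partial F_\xi$ on $T$ share $\xi(\mathfrak d)$ prongs equally.
\end{itemize}

Let $\varSigma$ be the closed surface of genus $2$, and let $\tau\in H_1(\varSigma\times S^1)$ be the class of the circle factor.

\begin{lem}\label{lem_braid}
There is a pseudo-Anosov pure braid on two strands in $\varSigma$ whose closed strands $K_1,K_2\subset\varSigma\times S^1$ both have homology class $\tau+\kappa$, with $\kappa\in H_1(\varSigma;\mathbb Z)$ primitive.
\end{lem}

\begin{proof}
Let $\alpha\in\pi_1(\varSigma)$ represent a filling geodesic, and write $[\alpha]$ as a multiple of a primitive class $u$. Choose $\beta$ such that $u,[\beta]$ belong to a basis of $H_1(\varSigma;\mathbb Z)$. Then $[\alpha^N\beta]$ is primitive for all $N$. The elements $\alpha,\beta$ do not commute, so for large $N$ the geodesic of $\alpha^N\beta$ closely follows that of $\alpha$ for many periods, and hence fills. This gives a filling curve $c_1$ with primitive class $\kappa$. Let $c_2$ be a simple closed curve of class $\kappa$, and take a pure braid whose strands trace $c_1$ and $c_2$.

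Forgetting the second strand gives the point-push along $c_1$, which is pseudo-Anosov by Kra's theorem \cite{Kra}. So the braid has infinite order, and a reducing curve would have to bound a disk containing both points. A power of the braid would preserve this disk, so that $c_1^N$ and $c_2^N$ would be freely homotopic for some $N\ge1$. This is impossible, as $c_1$ fills and $c_2$ does not.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_few}]
Let $M$ be the exterior of $K_1\cup K_2$, with boundary tori $T_1,T_2$. We regard $H^1(\varSigma\times S^1)$ as a subspace of $H^1(M)$. Let $\xi$ be a primitive class in this subspace whose direction is close to $\xi_0$. Then $\partial F_\xi$ consists of $2\xi(\tau+\kappa)$ meridians. Capping them off gives a fiber of $\varSigma\times S^1$, which has Euler characteristic $-2\xi(\tau)$. By linearity,
$$e(\xi)=2\xi(\tau)+2\xi(\tau+\kappa)\qquad\text{for all }\xi\in H^1(\varSigma\times S^1).$$

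Choose a loop $z$ in a fiber of $\xi_0$ such that $\kappa,[z]$ belong to a basis of $H_1(\varSigma;\mathbb Z)$. Choose $\eta,\omega\in H^1(\varSigma\times S^1;\mathbb Z)$ whose values on $(\tau,\kappa,z)$ are $(1,-1,0)$ and $(0,0,1)$ respectively. Both vanish on $T_1$ and $T_2$, and
$$e(\xi_0)=4,\qquad e(\eta)=2,\qquad e(\omega)=0.$$
Since $K_1$ and $K_2$ are homologous, some $\zeta\in H^1(M;\mathbb Z)$ takes the values $\pm1$ on both meridians. Subtracting a multiple of $\omega$, we may assume $\zeta(z)=0$. For large $k$, the class $\zeta+k\xi_0$ is a primitive class in $\mathcal C$ whose fiber has two boundary components. Hence $e(\zeta)=2e_0$ for an integer $e_0$.

Given $g$ and $n$, define integers $k$ and $0\le j<2n$ by $g-1=n(e_0+2k-1)+j$, and put
$$\xi=n(\zeta+k\xi_0)+j\eta+\omega.$$
This class is primitive because $\xi(z)=1$. As $g/n\to\infty$, we have $k\to\infty$ and $\xi/(nk)\to\xi_0$, uniformly in $n$. So if $g\ge C_0n$ with $C_0$ large, then $\xi\in\mathcal C$, $nk\ge g/4$, and
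$$\mathrm{ent}(\xi)\le\frac{2\,\mathrm{ent}(\xi_0)}{nk}\le\frac{8\,\mathrm{ent}(\xi_0)}{g}.$$

On each $T_i$, the class $\xi$ is $n$ times a primitive class. So $F_\xi$ has $n$ boundary components on each torus. Since $e(\xi)=2g-2+2n$, its genus is $g$. Each component on $T_2$ has $\zeta(\mathfrak d)+k\xi_0(\mathfrak d)$ prongs, which is at least $2$ if $C_0$ is large. Filling in these components gives a pseudo-Anosov class on $\varSigma_{g,n}$ with the same dilatation.
\end{proof}

\section{Square-tiled surfaces with moving punctures}

\subsection{The construction}

Fix integers $d,w,\sigma\ge1$, $r\ge0$ and $1\le s\le w$. Let $C$ be the disjoint union of $d$ cylinders $C_i=(\mathbb R/w\mathbb Z)\times[0,1]$, $0\le i<d$, each tiled by $w$ unit squares. Define $\Psi\colon C\to C$ as follows. For $i<d-1$, it maps $C_i$ to $C_{i+1}$ by the identity in coordinates. It maps $C_{d-1}$ to $C_0$ by
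$$(u,v)\mapsto(u+r+\sigma v,\ v).$$
For $0\le\nu<s$, let $Q_\nu=[\nu,\nu+1]\times[0,1]\subset C_0$, with top edge $t_\nu$ and bottom edge $b_\nu$. We assume:
\begin{quote}
(H1) The $\Psi$-orbits of $t_0,\dots,t_{s-1}$ are distinct, and each consists of $q=dw/s$ edges. The same holds for $b_0,\dots,b_{s-1}$.
\end{quote}
Choose pairwise distinct positive integers $n_0,\dots,n_{s-1}$. Gluing $\Psi^j(t_\nu)$ to $\Psi^{j-n_\nu}(b_\nu)$ by a translation, for all $j$ and $\nu$, gives a closed square-tiled surface $X$. The map $\Psi$ descends to a homeomorphism $\psi$ of $X$. We also assume:
\begin{quote}
(H2) $X$ is connected and has genus $g\ge2$.
\end{quote}

Next we thicken the horizontal edges of $X$. For each $\nu$, take arcs $\gamma^\nu_j$ for $0\le j<n_\nu+q$, and bigons $D^\nu_j$ for $0\le j<n_\nu$. The bigon $D^\nu_j$ has lower side $\gamma^\nu_j$, upper side $\gamma^\nu_{j+q}$, and one interior marked point $p^\nu_j$. All horizontal edges and arcs are oriented from left to right. Attach the cylinders by the identifications
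$$\gamma^\nu_j=\Psi^j(t_\nu),\qquad\gamma^\nu_{n_\nu+j}=\Psi^j(b_\nu)\qquad(0\le j<q).$$
Every arc has exactly one cell below it and one above it, so we obtain a closed oriented surface $S$. Collapsing each bigon to an arc gives a map $\pi\colon S\to X$ which is homotopic to a homeomorphism. Thus $S$ has genus $g$, and its set $P$ of marked points has $\sum_\nu n_\nu$ elements.

We define a homeomorphism $f$ of $(S,P)$. The square $Q_\nu$ and the bigon $D^\nu_0$, glued along $\gamma^\nu_0$, form a disk. Draw a new arc $\gamma^\nu_{n_\nu+q}$ in this disk, joining the endpoints of the bottom edge $\gamma^\nu_{n_\nu}$ and passing over $p^\nu_0$. It cuts the disk into two pieces:
\begin{itemize}
\item a bigon $D^\nu_{n_\nu}$ with lower side $\gamma^\nu_{n_\nu}$, which contains $p^\nu_{n_\nu}:=p^\nu_0$;
\item an unmarked square $Q'_\nu$ with bottom $\gamma^\nu_{n_\nu+q}$, top $\gamma^\nu_q$, and the same vertical sides as $Q_\nu$.
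\end{itemize}
Let $h\colon C\to S$ map each $Q_\nu$ onto $Q_\nu'$, fixing the vertical sides, and let it be the natural map on all other squares. Put
$$f=h\circ\Psi\ \text{ on }C,\qquad f(D^\nu_j,p^\nu_j)=(D^\nu_{j+1},p^\nu_{j+1})\quad(0\le j<n_\nu).$$
Both rules send $\gamma^\nu_j$ to $\gamma^\nu_{j+1}$. The cells $h(C)$ and $D^\nu_1,\dots,D^\nu_{n_\nu}$ form a decomposition of $S$ with the same gluing pattern as the original one. So, with matching parametrizations of the arcs, $f$ is an orientation-preserving homeomorphism. Its orbits on $P$ have lengths $n_0,\dots,n_{s-1}$. Moreover $\pi f$ is homotopic to $\psi\pi$ relative to the vertices.

\subsection{The map $f$ is pseudo-Anosov}

Let $\tilde S$ and $\tilde X$ be the universal covers. Each lift $G$ of $f^j$ corresponds under $\pi$ to a lift $\bar G$ of $\psi^j$, and the two induce the same automorphism of the deck group. We call lifts of the cylinders {\it strips}. The vertical coordinate defines a height function on $\tilde X$, which every $\bar G$ changes by an integer constant.

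For a lift $\tilde p$ of a marked point $p$, let $\varepsilon(\tilde p)$ be the horizontal edge of $\tilde X$ onto which its bigon collapses. For $j\in\mathbb Z$ put
$$\varepsilon_j=\bar G^{-1}\bigl(\varepsilon(G\tilde p)\bigr),\qquad G\text{ any lift of }f^j.$$
This does not depend on $G$. The map $f$ carries $D^\nu_i$ to $D^\nu_{i+1}$, and only in the last step, from $D^\nu_{n_\nu-1}$ to $D^\nu_{n_\nu}$, does the marked point pass through a square. Hence:
\begin{quote}
$(*)$ If $p$ is in the $\nu$th orbit, then $\varepsilon_{j+1}=\varepsilon_j$ unless $f^j(p)=p^\nu_{n_\nu-1}$. In that case $\varepsilon_j$ lies on the bottom of a strip and $\varepsilon_{j+1}$ lies on its top.
\end{quote}

\begin{lem}\label{lem_pA}
The mapping class of $f$ on $(S,P)$ is pseudo-Anosov.
\end{lem}

\begin{proof}
If $N$ is a positive multiple of $q$, then $\psi^N$ is the identity on the horizontal edges. It is a product of nonzero powers, all of the same sign, of the Dehn twists about the cores of the cylinders. The cores are closed geodesics of $X$, hence essential. So $f$ has infinite order.

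Suppose that $f$ is reducible. After an isotopy relative to $P$, which does not affect the action of the lifts on marked points, $f$ preserves the orbit of a reducing curve $c$.
\medskip

{\it Case 1: $c$ bounds a disk $\Delta\subset S$.} The disk contains at least two marked points. Its images are disjoint disks, permuted cyclically with some period $N$. Let $G$ be the lift of $f^N$ which preserves a lift $\tilde\Delta$, and let $\bar G$ lower heights by $m\in\mathbb Z$.

Let $p\in\Delta$ belong to the $\nu$th orbit. Then $N$ divides $n_\nu$, and $G^{n_\nu/N}$ fixes the lift of $p$ in $\tilde\Delta$. So $\varepsilon_{n_\nu}=\bar G^{-n_\nu/N}(\varepsilon_0)$. By $(*)$, this edge is higher than $\varepsilon_0$ by exactly $1$. Thus $mn_\nu/N=1$, and $n_\nu=N$. As the $n_\nu$ are distinct, only one orbit meets $\Delta$, and it does so in one point. This is a contradiction.
\medskip

{\it Case 2: $c$ is essential in $S$.} Choose a multiple $N$ of $q$ with $f^N(c)=c$. The multitwist $\psi^N$ fixes the class of $\pi(c)$, so $\pi(c)$ can be homotoped off the cores. It is therefore homotopic to a cyclically reduced closed path of horizontal edges. Replacing $c$ by one of its images, we may assume that this path runs over some $t_\nu$.

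Distinct horizontal prongs of $X$ make angles of at least $\pi$, so the path lifts to a horizontal geodesic line $L\subset\tilde X$. It is invariant under a deck transformation $\theta$ representing $c$. By our choice of $c$, some lifted marked point $\tilde p$ has $\varepsilon_0=\varepsilon(\tilde p)\subset L$.

Let $\bar G$ be the lift of $\psi^N$ which fixes $L$ pointwise, and $G$ the corresponding lift of $f^N$. Both commute with $\theta$. Since $g\ge2$, exactly one lift $\tilde c$ of $c$ is invariant under $\theta$. Hence $G$ preserves $\tilde c$ with its orientation, and so $G$ preserves each side of $\tilde c$.

Let $E^+$ and $E^-$ be the strips just above and just below $\varepsilon_0$. Let $U^\pm$ be the half-plane bounded by the core line of $E^\pm$ and disjoint from $L$. Then $U^+$ and $U^-$ lie on opposite sides of $L$, and $\bar G$ preserves each of them, as well as heights.

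By $(*)$, as $j$ increases from $0$, the edge $\varepsilon_j$ first crosses $E^+$ and then keeps crossing strips upwards. It stays in $U^+$, and its height tends to $+\infty$. Likewise, as $j\to-\infty$, it stays in $U^-$ and its height tends to $-\infty$. The same is then true of the edges
$$\varepsilon(G^{\pm i}\tilde p)=\bar G^{\pm i}(\varepsilon_{\pm iN}),\qquad i\to\infty.$$
These edges are thus on opposite sides of $L$ and arbitrarily far from it. The image of $\tilde c$ in $\tilde X$ is homotopic to $L$ by a homotopy with bounded tracks. So $G^i\tilde p$ and $G^{-i}\tilde p$ lie on opposite sides of $\tilde c$ for large $i$, a contradiction.
\end{proof}

\subsection{The dilatation of $f$}

\begin{lem}\label{lem_dil}
Let $m=\min_\nu n_\nu$. The dilatation $\lambda$ of $f$ satisfies $(\lambda^m-1)(\lambda^d-1)\le2\sigma$.
\end{lem}

\begin{proof}
Let $t>1$ solve $(t^m-1)(t^d-1)=2\sigma$, and put $E=\sigma t^q/(t^d-1)$. We must show $\lambda\le t$.

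Consider the graph formed by the arcs $\gamma^\nu_j$, $0\le j<n_\nu+q$, and the vertical edges of the squares. Give $\gamma_j^\nu$ the weight $t^j$, and give each vertical edge of $C_i$ the weight $Et^i$. We claim that the image of each edge is homotopic in $S\setminus P$, relative to its endpoints, to an edge path of at most $t$ times its weight.

This is clear for $\gamma^\nu_j$ with $j<n_\nu+q-1$, and for the vertical edges of $C_i$ with $i<d-1$. Two cases remain.
\begin{itemize}
\item A vertical edge of $C_{d-1}$ is sent by $\Psi$ to a segment homotopic in $C_0$ to a vertical edge followed by $\sigma$ top edges. The map $h$ fixes the vertical edge and sends each top edge to some $\gamma^\nu_j$ with $j\le q$. The total weight is at most $E+\sigma t^q=Et^d$.
\item The image of $\gamma^\nu_{n_\nu+q-1}$ is the bottom of $Q'_\nu$. It is homotopic to the other three sides of $Q'_\nu$, whose total weight is $2E+t^q=t^{m+q}\le t^{n_\nu+q}$.
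\end{itemize}
This proves the claim.

The graph cuts $S$ into squares and once-marked bigons, so every closed curve $c\subset S\setminus P$ is homotopic to an edge path. By the claim, the length of the homotopy class of $f^j(c)$ is $O(t^j)$. For an essential simple closed curve this length has exponential growth rate $\lambda$ \cite{FLP,FM}. Hence $\lambda\le t$.
\end{proof}

\subsection{Proofs of theorems}

\begin{proof}[Proof of Theorem~\ref{thm_upper}]
Write $g-1=dk$, and take
$$w=2k+1,\qquad r=k,\qquad\sigma=1,\qquad s=1,\qquad n_0=n.$$
The map $\Psi^d$ shifts the bottom edges of each cylinder by $k$, and the top edges by $k+1\equiv-k\pmod w$. Both shifts are coprime to $w$, so (H1) holds.

In $X$, the top of $C_i$ is glued to the bottom of $C_{i-n}$, with indices modulo $d$. Since $\gcd(d,n)=1$, the surface $X$ is connected. As the two shifts are opposite, there is a constant $c_i$ such that the top edge $[u,u+1]$ of $C_i$ is glued to the bottom edge $[c_i-u,c_i-u+1]$. So the bottom vertex $c_i-u$ is identified with the top vertex $u$, and also, through the next edge, with the top vertex $u+2$. Since $w$ is odd, all top vertices of $C_i$ are identified. Thus $X$ has $d$ vertices, $2dw$ edges and $dw$ squares, and
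$$\chi(X)=d-dw=2-2g.$$
So (H2) holds. Lemmas~\ref{lem_pA} and~\ref{lem_dil} give a pseudo-Anosov class on $\varSigma_{g,n}$ with $(\lambda^n-1)(\lambda^d-1)\le2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_lower}]
Apply Lemma~\ref{lem_period} to a pseudo-Anosov homeomorphism with dilatation $\delta_{g,n}$. In the first case the inequality is immediate. In the second it follows from Proposition~\ref{prop_key}.
\end{proof}

\begin{proof}[Proofs of Corollary~\ref{cor_W} and Theorem~\ref{thm_main}]
The corollary follows from Theorems~\ref{thm_upper} and~\ref{thm_lower} by Lemma~\ref{lem_roots}(1) and (3). For its last assertion take $d=g-1\ge g/2$. Taking $d=1$ instead gives $n\log\delta_{g,n}=W(n)+O_g(1)$, which is Theorem~\ref{thm_main}.
\end{proof}

For Theorem~\ref{thm_plane} we need a second family, which has no arithmetic restriction.

\begin{lem}\label{lem_two}
Let $g\ge2$, $n\ge5$ and $m=\lfloor(n-1)/2\rfloor$. Then $(\delta_{g,n}^{\,m}-1)(\delta_{g,n}^{\,g}-1)\le4$.
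\end{lem}

\begin{proof}
Take
$$d=g,\qquad w=\sigma=s=2,\qquad r=0,\qquad n_0=m,\qquad n_1=m+1.$$
Then (H1) holds with $q=g$. The top edge $[\nu,\nu+1]$ of $C_i$ is glued to the bottom edge $[\nu,\nu+1]$ of $C_{i-n_\nu}$. Since $n_1-n_0=1$, the surface $X$ is connected, and for each $u\in\{0,1\}$ all vertices with first coordinate $u$ are identified. So $X$ has two vertices and $\chi(X)=2-2g$. Lemmas~\ref{lem_pA} and~\ref{lem_dil} now prove the claim for $n=2m+1$.

The map $\psi$ fixes both vertices, and it permutes the $g\ge2$ cylinders cyclically and preserves no horizontal edge. By the Hopf trace formula its Lefschetz number is $2$. So the pseudo-Anosov representative of $f$ has a fixed point in $S$. This point is not in $P$, because $n_0,n_1\ge2$. Marking it proves the claim for $n=2m+2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_plane}]
By Corollary~\ref{cor_W}, there is an absolute constant $C_2$ such that $n\log\delta_{g,n}\ge\frac12\log(2+n/g)$ whenever $n\ge C_2g$. This gives the lower bound in that range. For $n<C_2g$ it follows from \eqref{eq_Penner}.

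The upper bound is due to Penner \cite{Penner} if $n=0$, and it follows from Proposition~\ref{prop_few} if $n\ge1$ and $g\ge C_0n$. If $g<C_0n$ and $n\ge5$, then Lemmas~\ref{lem_two} and~\ref{lem_roots}(2), together with $n/4\le m\le n$, give
$$\log\delta_{g,n}\le\frac4n\log\Bigl(5+\frac{5n}g\Bigr)\le12(C_0+1)\,\frac{\log(2+n/g)}{g+n}.$$
Only finitely many pairs $(g,n)$ remain, and they are absorbed in the constant.
\end{proof}

\begin{rem}
The family in the proof of Theorem~\ref{thm_upper} was suggested by the fibered classes $(1,n,-n-1)$ of the magic manifold, in the coordinates of \cite{KT}. Their fibers have genus one, and their dilatations are the largest roots of
$$t^{2n+2}-t^{2n+1}-t^{n+2}-t^n-t+1,$$
whose logarithms are asymptotic to $\log n/n$. In those examples the point of short period is a puncture with one prong. In our construction the vertices of $X$ take its place and carry the genus.
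\end{rem}

\end{document}
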